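\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{definition}[equation]{Definition}
\newtheorem{hypo}[equation]{Hypothesis}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\calO{\mathcal O}\def\calB{\mathcal B}\def\calG{\mathcal G}
\def\calL{\mathcal L}\def\calN{\mathcal N}\def\calP{\mathcal P}\def\calK{\mathcal K}
\def\gothg{\mathfrak g}\def\gothm{\mathfrak m}\def\gothn{\mathfrak n}\def\gothp{\mathfrak p}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\Swan}{\mathrm{Swan}}
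\newcommand{\rsw}{\mathrm{rsw}}
\newcommand{\Rsw}{\mathrm{Rsw}}
\newcommand{\dlog}{d\log}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Hasse-Arf Theorems for Refined Swan Conductors\\ and over Regular Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discrete valuation field with arbitrary residue field of characteristic $p>0$. We show that the product of the refined Swan conductors of a Galois representation is defined over the graded ring of $K$. In particular the Swan conductor is an integer for every $p$. We then extend the Hasse-Arf theorem to excellent regular local rings of any dimension, including those of mixed characteristic. Along the monomial valuations of a normal crossings divisor, the Swan conductor of a representation with finite image is the maximum of finitely many linear forms with integer coefficients. For such representations, this answers a question of Xiao.
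\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Main results}

Let $K$ be a complete discrete valuation field with residue field $k$ of characteristic $p>0$. Let $\rho$ be a representation of $G_K$ in characteristic zero with finite monodromy. The logarithmic filtration of Abbes and Saito \cite{AS} attaches to $\rho$ its breaks $b_1\ge\dots\ge b_d\ge0$, where $d=\dim\rho$. Their sum is $\Swan(\rho)$. In mixed characteristic, Xiao \cite{Xiao} proved that $\Swan(\rho)$ lies in $\ZZ$ if $p>2$ and in $\frac12\ZZ$ if $p=2$. He also asked \cite[\S0.3]{Xiao} whether Swan conductors vary in a convex and piecewise linear way over the ring $\calO_K\llbracket t_1,\dots,t_n\rrbracket$. We strengthen his theorem in two directions.

The first concerns leading terms. Put $\gr K=\bigoplus_{n\in\ZZ}\gothm_K^n/\gothm_K^{n+1}$. Let $\gr\bar K$ be the analogous $\QQ$-graded ring of a separable closure, and let $\Omega_K=\Omega^1_k(\log)$. Each positive break $b$ comes with a refined Swan conductor in $\gr_{-b}\bar K\otimes_k\Omega_K$. We write $\Rsw(\rho)$ for the product of all of them. It is a nonzero element of $\gr_{-\Swan(\rho)}\bar K\otimes_k\Sym\Omega_K$.

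The second concerns higher dimensional bases. Let $t_1,\dots,t_n$ be part of a regular system of parameters of a regular local ring $R$. Each nonzero $r\in\QQ_{\ge0}^n$ defines a monomial valuation with $v_r(t_j)=r_j$. A representation of the fundamental group of $\Spec R[1/t_1\cdots t_n]$ has breaks $b_i(r)$ at $v_r$, measured on the scale of $v_r$. Put $B_i(r)=b_1(r)+\dots+b_i(r)$, so that $B_d(r)$ is the Swan conductor at $v_r$.

\begin{thm}
Let $p$ be any prime.
\begin{enumerate}
\item (Refined Hasse-Arf theorem) For $K$ and $\rho$ as above, $\Rsw(\rho)$ lies in $\gr K\otimes_k\Sym\Omega_K$. In particular $\Swan(\rho)\in\ZZ$.
\item (Hasse-Arf theorem in higher dimension) Let $R$ be an excellent regular local ring of residue characteristic $p$. Let $\rho$ be a representation of $\pi_1(\Spec R[1/t_1\cdots t_n])$ in characteristic zero, with finite image and dimension $d$. Then there is a finite set $\Xi\subset\ZZ^n$ such that
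\[
B_d(r)=\max_{a\in\Xi}\,\langle a,r\rangle\qquad\text{for all }r\in\QQ^n_{\ge0}.
\]
Each function $d!\,B_i$ has an expression of the same form.
\item In the situation of 2, let $R\to\calO_K$ be any homomorphism to a complete discrete valuation ring such that $r_j=v_K(t_j)$ is finite for all $j$. Then the sum of the $i$ largest breaks of $\rho|_K$ is at most $B_i(r)$.
\end{enumerate}
\end{thm}

These statements are Theorems~\ref{T:refined}, \ref{T:polyhedral} and \ref{T:traits}. The case $R=\calO_K$ of part 2 is the integrality of the Swan conductor. The case $R=\calO_K\llbracket t_1,\dots,t_n\rrbracket$, with the divisor $\pi_Kt_1\cdots t_n$, is the setting of Xiao's question.

The other assertions of Xiao's main theorem concern Artin conductors and graded quotients. Saito \cite{Saito3,SaitoGr} has proved them with no exceptional case, and we use his results. Part 1 was known for characters, by Kato and Saito \cite{KS}. It was also known for extensions of ramification index one with monogenic purely inseparable residue extension, by Hu \cite{Hu}, who built on Kato \cite{Kato}. Our proof reduces to Hu's case.

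For smooth varieties in characteristic $p$, part 2 is Kedlaya's theorem \cite{Ked2} on differential Swan conductors. Ramero \cite{Ramero} and Bah \cite{Bah} proved variation theorems on $p$-adic annuli. Their conductors are geometric: they are computed after extending the field of constants, whereas ours are not. For varieties in characteristic $p$, inequalities of the kind in part 3 go back to Deligne and Laumon \cite{Laumon}; see \cite{HY,HuLog,HT} for later work, and \cite{Andre} for the complex analogue.

\subsection{Idea of the proof}

\textbf{\underline{Step I:} Rationality.} Kato and Saito construct an extension $K'/K$ over which Hu's theorem applies. Passing to $K'$ amounts to evaluating the polynomial $\Rsw(\rho)$ at a generic point. Applying a derivation to this one value shows that all coefficients of the polynomial are rational.

\medskip
\textbf{\underline{Step II:} Conductors as dimensions.} We need to know that the Artin conductor does not increase under specialization of traits. By a theorem of Chai, Yu and de Shalit \cite{CY}, this conductor measures the N\'eron model of a torus. We put the points of the torus into one perfect group scheme over the parameter space of the traits. The inequality then follows from the semicontinuity of fiber dimension, and the argument is the same in all characteristics.

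\medskip
\textbf{\underline{Step III:} Partial sums.} Extracting roots of the $t_j$ turns Step II into an inequality for Swan conductors. To reach $B_i$, we tensor with a representation nearly all of whose breaks are close to a prescribed value. This gives part 3 and the convexity of $B_i$.

\medskip
\textbf{\underline{Step IV:} Polyhedrality.} We prove continuity at the boundary of the cone by expressing breaks through Taylor coefficients that do not depend on the valuation. Convexity, continuity and the integrality from Step I then force polyhedrality. This last deduction is an idea of Kedlaya \cite{Ked1}.

\subsection{What is not proved}

As in Xiao's theorem, the coefficients have characteristic zero. For a lisse $\ell$-adic sheaf with infinite monodromy, we obtain part 1, and we obtain that $B_d$ is continuous and piecewise linear with integer coefficients (Remark~\ref{R:l-adic}). We do not prove convexity or part 3 for such sheaves.

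\subsection{Structure of the paper}

Section 1 recalls the ramification theory that we use and sets up monomial valuations. Section 2 carries out Step II. Section 3 contains the other steps.

\subsection{Notation}

We put $\NN=\{0,1,2,\dots\}$, and $e_1,\dots,e_n$ is the standard basis of $\ZZ^n$. Representations are finite dimensional over a field of characteristic zero, which we enlarge when convenient. The symbols $K,K',\dots$ denote complete discrete valuation fields, with normalized valuations $v_K,v_{K'},\dots$. The word \emph{break} always refers to the logarithmic filtration. In residue characteristic zero, all breaks are $0$. We write $B_i(\rho|_K)$ for the sum of the $i$ largest breaks of $\rho$ over $K$.

\section{Background Reviews}

\subsection{Ramification filtrations}

Let $\Fil^\bullet G_K$ and $\Fil_{\log}^\bullet G_K$ be the filtrations of \cite{AS}. They define $\Art(\rho)$ and $\Swan(\rho)$ as in \cite[\S1.2]{Xiao}. When the residue field is perfect, these are the classical conductors.

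\begin{proposition}\label{P:AS}
Let $K$ have residue characteristic $p$, and let $a\in\QQ_{>0}$.
\begin{enumerate}
\item[(1)] Let $L$ be a finite \'etale $K$-algebra, with $\calO_L=\calO_K[X_1,\dots,X_l]/I$. Let $AS^a$ be the subspace of the closed unit polydisc on which $v_K(g)\ge a$ for all $g\in I$. Its geometric connected components correspond to the orbits of $\Fil^aG_K$ on $\Hom_K(L,\bar K)$ \emph{\cite[Theorem 3.3]{AS}}.
\item[(2)] We have $\Fil^{a+1}G_K\subseteq\Fil^a_{\log}G_K\subseteq\Fil^aG_K$ \emph{\cite[\S3]{AS}}. Hence $\Swan(\rho)\le\Art(\rho)\le\Swan(\rho)+\dim\rho$. If $L/K$ is finite separable of ramification index $1$, then $\Fil^aG_K$ and $\Fil^a_{\log}G_K$ have the same orbits on $\Hom_K(L,\bar K)$ \emph{\cite[Lemma 4.4]{KS}}.
\item[(3)] If $K'/K$ is any extension of ramification index $e$, then $\Fil^{ea}G_{K'}$ maps into $\Fil^aG_K$, and likewise for the logarithmic filtration \emph{\cite[4.3]{KS}}. In particular $\Art(\rho|_{K'})\le e\,\Art(\rho)$.
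\item[(4)] There is an extension $K'/K$ of ramification index $1$ with algebraically closed residue field such that $\Art(\rho|_{K'})=\Art(\rho)$ for all $\rho$ \emph{\cite[Propositions 1.1.12 and 4.2.4]{SaitoGr}}.
\end{enumerate}
\end{proposition}

The extension in (4) is the generic residual perfection, an idea of Borger \cite{Borger}, followed by an unramified extension.

\subsection{Refined Swan conductors}

\begin{notation}\label{N:Omega}
Let $\pi$ be a uniformizer of $K$, and let $(\beta_j)_{j\in J}$ lift a $p$-basis of $k$. The $k$-vector space $\Omega_K$ has the basis $\omega_0=\dlog\pi$, $\omega_j=\dlog\beta_j$ $(j\in J)$. There is a derivation
\[
d:\gr K\to\gr K\otimes_k\Omega_K,\qquad d(c\pi^n)=\pi^n(dc+nc\,\dlog\pi)\quad(c\in k).
\]
It sends the initial form of $x\in K^\times$ to that form times $\dlog x$, so it commutes with extensions of $K$. A homogeneous element is killed by $d$ if and only if it is a $p$-th power in $\gr K$.
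\end{notation}

\begin{proposition}[{\cite{Saito3}; see also \cite[\S4]{KS}}]\label{P:rsw}
For $b\in\QQ_{>0}$, the group $\Fil^b_{\log}G_K/\Fil^{b+}_{\log}G_K$ is abelian and killed by $p$. There is a canonical injection $\rsw$ from its group of $\mathbb F_p$-valued characters to $\gr_{-b}\bar K\otimes_k\Omega_K$. It is functorial for extensions $K'/K$ and for embeddings $\bar K\to\bar K'$ over them.
\end{proposition}

\begin{definition}
Fix a primitive $p$-th root of unity in the coefficient field. The part of $\rho$ with break $b>0$ is a sum of nontrivial characters $\chi$ of $\Fil^b_{\log}G_K/\Fil^{b+}_{\log}G_K$. We define $\Rsw(\rho)=\prod\rsw(\chi)$, where the product is over all $b>0$ and all $\chi$, with multiplicities.
\end{definition}

The following is immediate from Proposition~\ref{P:rsw}.

\begin{lemma}\label{L:inj}
Let $K'/K$ have ramification index $e$. Suppose that $\gr\bar K\otimes\Omega_K\to\gr\bar K'\otimes\Omega_{K'}$ is injective. Then the breaks of $\rho|_{K'}$ are $e$ times those of $\rho$, and $\Rsw(\rho|_{K'})$ is the image of $\Rsw(\rho)$.
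\end{lemma}

This applies, for example, to a \emph{Gauss extension}, by which we mean the completion of a purely transcendental extension for the $1$-Gauss norm.

\begin{proposition}\label{P:cited}
Let $L/K$ be a finite Galois extension.
\begin{enumerate}
\item[(1)] \emph{(Epp; \cite[Theorem 2.1]{KS})} There is a finite extension $K'/K$ with separable residue extension such that $LK'/K'$ has ramification index $1$.
\item[(2)] \emph{(\cite[Theorem 10.4 and Corollary 10.5]{Hu})} Suppose that $p$ is not a uniformizer of $K$, that $L/K$ has ramification index $1$, and that its residue extension is purely inseparable and generated by one element. Then $\Rsw(\rho)\in\gr K\otimes_k\Sym\Omega_K$ for every representation $\rho$ of $\mathrm{Gal}(L/K)$.
\end{enumerate}
\end{proposition}

\subsection{Monomial valuations}

\begin{hypo}\label{H:snc}
Let $R$ be a regular local ring of residue characteristic $p$ or $0$, and let $t_1,\dots,t_n$ be part of a regular system of parameters. Let $\rho$ be a representation of $\pi_1(\Spec R[1/t_1\cdots t_n])$ with finite image $G$ and dimension $d$.
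\end{hypo}

\begin{definition}
For $0\ne r\in\NN^n$, put $\gothp_r=(t_j:r_j>0)$. The monomial valuation $v_r$ is centered at $\gothp_r$. Its value on a finite sum $\sum c_at^a$ of distinct monomials in the $t_j\in\gothp_r$, with units $c_a$ of $R_{\gothp_r}$, is $\min\langle a,r\rangle$. Let $K_r$ be the completion of $\Frac R$ at $v_r$. We define $b_i(r)$ to be $\gcd(r)$ times the $i$-th largest break of $\rho|_{K_r}$, and we put $b_i(0)=0$. Then $b_i(Nr)=Nb_i(r)$, so $b_i$ and $B_i=b_1+\dots+b_i$ extend to homogeneous functions on $\QQ_{\ge0}^n$.
\end{definition}

\begin{construction}
For an $n\times m$ matrix $A$ with entries in $\NN$, put
\[
R_A=R[x_1,\dots,x_m,u_1^{\pm1},\dots,u_n^{\pm1}]\Big/\Big(t_i-u_i\prod_jx_j^{A_{ij}}:1\le i\le n\Big).
\]
The ideal $(x_1,\dots,x_m)$ is prime. We denote the localization at this prime by $R_A^\circ$. We pull $\rho$ back to $\Spec R_A[1/x_1\cdots x_m]$.
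\end{construction}

\begin{lemma}\label{L:toric}
\begin{enumerate}
\item[(1)] Each local ring of $R_A$ is regular, and the $x_j$ in its maximal ideal are part of a regular system of parameters.
\item[(2)] For $s\in\NN^m$, the breaks of $\rho$ at the monomial valuation $v_s$ of $R_A^\circ$ are the numbers $b_i(As)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a prime of $R[x,u^{\pm1}]$ containing the $n$ relations. Let $I$ and $J$ index the $t_i$ and the $x_j$ that lie in it. Locally, the relations and the $x_j$ $(j\in J)$ generate the same ideal as the elements
\[
x_j\ (j\in J),\qquad t_i\ (i\in I),\qquad u_i-t_i\textstyle\prod_jx_j^{-A_{ij}}\ (i\notin I).
\]
These $n+|J|$ elements are part of a regular system of parameters. Hence so are the former $n+|J|$ elements.

(2) View $r\in\NN^n$ as a one-column matrix, and let $K_r^\natural$ be the completed fraction field of the discrete valuation ring $R_r^\circ$. We claim that the breaks of $\rho|_{K_r^\natural}$ are the $b_i(r)$. This is clear if $r=0$ or if the residue field $\kappa$ of $\gothp_r$ has characteristic zero.

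Otherwise, the residue field of $K_r^\natural$ is $\kappa(u_i:r_i>0)$, and its valuation restricts to $v_r$. The ring $\gr K_r$ is the graded fraction field of $\kappa[t_i:r_i>0]$. So $\Omega_{K_r}$ is spanned by the $\dlog t_i$ with $r_i>0$ and the differentials of a $p$-basis of $\kappa$. Since $\dlog t_i$ maps to $\dlog u_i+r_i\dlog x$, the images of these generators in $\Omega_{K_r^\natural}$ are linearly independent. The claim follows from Lemma~\ref{L:inj}.

Finally, $(R_A)_s$ is a Laurent polynomial ring over $R_{As}$. So the field $K_s^\natural$ formed from $R_A^\circ$ is a Gauss extension of $K_{As}^\natural$. Now apply the claim to both rings.
\end{proof}

\begin{notation}\label{N:root}
For $R=\calO_K$, $t_1=\pi$ and $A=(N)$, the construction gives a field $K^{(N)}$ with a uniformizer $\varpi$ such that $\pi=u\varpi^N$. Its residue field is $k(u)$. Passing to $K^{(N)}$ multiplies all breaks by $N$.
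\end{notation}

\section{Construction of a Group Scheme}

Throughout this section, $R$ is a regular local ring of residue characteristic $p$. We fix a product $f=f_1\cdots f_m$ of pairwise non-associate prime elements with $p\in(f_j)$ for all $j$. Let $\rho$ be a representation of $\pi_1(\Spec R[1/f])$ with finite image $G$ and dimension $d$. Let $K_j$ be the completed fraction field of $R_{(f_j)}$. Our aim is the inequality
\[
\Art(\rho|_K)\le\sum_{j=1}^m v_K(f_j)\,\Art(\rho|_{K_j})\tag{$*$}
\]
for every local homomorphism $R\to\calO_K$ that does not kill $f$. It is trivial for $m=0$, so we assume $m\ge1$.

\subsection{A family of traits}

\begin{hypo}\label{H:dim2}
Until Subsection~\ref{S:ineq}, $R$ is complete of dimension $2$, with algebraically closed residue field $k$ and regular parameters $t,z$. We take $\calO_K=R/(t)$.
\end{hypo}

Put $W=W(k)$, so that $R$ is a $W\llbracket t\rrbracket$-algebra. The residue field $\kappa_j$ of $K_j$ is an extension of $k(\!(t)\!)$ of degree $v_K(f_j)$. Let $\calB$ be the normalization of $R$ in the $G$-torsor over $R[1/f]$ defined by $\rho$. It is finite and Cohen-Macaulay, hence free over $R$.

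\begin{lemma}\label{L:prepare}
In proving $(*)$, we may assume the following.
\begin{enumerate}
\item[(a)] $\rho$ is given by a $\ZZ[G]$-lattice $\Lambda$.
\item[(b)] Each $\kappa_j$ is separable over $k(\!(t)\!)$.
\item[(c)] Each $\calB\otimes_R\calO_{j,\infty}$ is normal, where $\calO_{j,\infty}=\bigcup_\nu R_{(f_j)}[t^{1/p^\nu}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Conductors depend only on the dimensions of the invariants under subgroups of $G$. So we may replace $\rho$ by a multiple of the sum of its Galois conjugates.

(b) In $\Omega^1_{\kappa_j}$, the forms $dt$ and $dz$ are not both zero. Hence $dt$ and $d(tz)$ are not both zero. Replace $t$ by $t(1+cz)$, with $c\in W$ avoiding finitely many residue classes.

(c) By (b), $\calO_{j,\infty}$ is a discrete valuation ring with uniformizer $f_j$ and perfect residue field. Its normalization in the torsor is finite, so it is generated by elements defined at a finite level $\nu$. Replace $(R,t)$ by $(R[t^{1/p^\nu}],t^{1/p^\nu})$. This preserves Hypothesis~\ref{H:dim2}, the ring $\calO_K$, the primality of the $f_j$, and (b). By Proposition~\ref{P:AS}(3), it does not increase the right side of $(*)$.
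\end{proof}

We assume (a)--(c) until Subsection~\ref{S:ineq}. Let $\mathcal V$ be the perfection of $k\llbracket t\rrbracket$. For a perfect $\mathcal V$-algebra $S$, the ring $W(S)$ is a $W\llbracket t\rrbracket$-algebra via $t\mapsto[t]$.

\begin{lemma}\label{L:greenberg}
Let $\mathcal M$ be a finite $W\llbracket t\rrbracket$-module that is killed by a power of $p$ and has no $t$-torsion. Then $S\mapsto\mathcal M\otimes_{W\llbracket t\rrbracket}W(S)$ is represented by the perfection of an affine space over $\mathcal V$. This construction is exact in $\mathcal M$.
\end{lemma}

\begin{proof}
The kernels of the powers of $p$ filter $\mathcal M$, with quotients free over $k\llbracket t\rrbracket$. Since $W(S)$ has no $p$-torsion, these quotients and $\mathcal M$ have no higher Tor with $W(S)$. This gives exactness. If $(\mu_i)$ lifts bases of the quotients, then $(s_i)\mapsto\sum\mu_i\otimes[s_i]$ is a functorial bijection.
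\end{proof}

The lemma applies to any finite free module over $R/f^N$. For $S=k$, the ring $R/f^N\otimes W(S)$ is $\calO_K/f^N$. We now describe the geometric generic fiber. Let $\kappa$ be an algebraic closure of $k(\!(t)\!)$.

\begin{lemma}\label{L:generic}
We have $\varprojlim_N R/f^N\otimes_{W\llbracket t\rrbracket}W(\kappa)=\prod_\alpha\calO_\alpha$, where the $\calO_\alpha$ are complete discrete valuation rings with residue field $\kappa$. For each $j$, exactly $v_K(f_j)$ of them are extensions of $R_{(f_j)}$, of ramification index $1$, and these account for all the factors. Each $\calB\otimes_R\calO_\alpha$ is normal.
\end{lemma}

\begin{proof}
We have $(R/f^N)[1/t]=\prod_jR_{(f_j)}/f_j^N$. The ring $W(\kappa)$ is flat over $W\llbracket t\rrbracket_{(p)}$. So the $j$-th factor of the tensor product is flat over $R_{(f_j)}/f_j^N$. By (b), its reduction $\kappa_j\otimes_{k(\!(t)\!)}\kappa$ is a product of $v_K(f_j)$ copies of $\kappa$. This proves the first two assertions.

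Each $\calO_\alpha$ over $R_{(f_j)}$ contains the $[t^{1/p^\nu}]$, so it is a completed unramified extension of $\calO_{j,\infty}$. Normality then follows from (c).
\end{proof}

\subsection{Approximate invariants}

Let $\calG$ be the smooth affine $R$-group scheme $A\mapsto(\calB\otimes_RA)^\times\otimes\Lambda$, on which $G$ acts diagonally. Its Lie algebra is $\gothg=\calB\otimes\Lambda$. A basis of $\Lambda$ identifies $\calG$ with an open subscheme of $\gothg$. This gives a meaning to $1+y$ for $y\in f\gothg$.

Let $\calG'$ be the product of $|G|$ copies of $\calG$, with Lie algebra $\gothg'$. Consider
\[
\partial:\calG\to\calG',\qquad\partial(u)=(g(u)/u)_{g\in G},
\]
and let $\psi:\gothg\to\gothg'$ be its derivative. Over $R[1/f]$, \'etale descent shows that $\ker\partial$ is the torus $T$ with cocharacter lattice $\Lambda$, and that $\psi$ has projective cokernel.

\begin{construction}\label{C:P}
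Choose $s:\gothg'[1/f]\to\gothg[1/f]$ with $\psi s\psi=\psi$ and $s\psi s=s$. Then $\varepsilon=s\psi$ is a projector with kernel $\Lie T$. Put
\[
E=\gothg\cap\ker\varepsilon,\qquad C=\gothg\cap\ker(1-\varepsilon),\qquad\calL=E\oplus C\subseteq\gothg.
\]
The modules $E$ and $C$ are kernels of maps between finite free modules. They are therefore free, because $R$ is regular of dimension $2$.

Let $\widetilde\calB$ be the normalization of $\calB/t\calB$. Fix $c\ge1$ such that
\[
f^c\gothg\subseteq\calL,\qquad f^cs(\gothg')\subseteq C,\qquad f^c(\widetilde\calB\otimes\Lambda)\subseteq\calL/t\calL.
\]
Let $M\ge c$ and $N=M+c$. For a perfect $\mathcal V$-algebra $S$, let $\calP(S)$ be the group of $u\in\calG(R/f^N\otimes W(S))$ satisfying two conditions:
\begin{itemize}
\item $\partial u=1+f^My$ for some $y\in\gothg'/f^c\gothg'\otimes W(S)$;
\item $y$ is killed by the map $f^cs:\gothg'/f^c\gothg'\to C/f^cC$.
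\end{itemize}
By Lemma~\ref{L:greenberg}, $\calP$ is cut out by finitely many equations in a perfect affine space over $\mathcal V$.
\end{construction}

Let $\calO$ be $\calO_K$ or one of the $\calO_\alpha$. The same two conditions define a perfect algebraic subgroup $\calP_\calO$ of the Greenberg realization of $\calG(\calO/f^N)$. The closed fiber of $\calP$ is $\calP_{\calO_K}$, and its geometric generic fiber is $\prod_\alpha\calP_{\calO_\alpha}$.

Up to a universal homeomorphism, $\calP$ is of finite presentation over $\mathcal V$. Its fibers are groups, so they are equidimensional. Chevalley's semicontinuity theorem \cite[13.1.3]{EGA}, applied along the unit section, gives
\begin{equation}\label{E:semicont}
\dim\calP_{\calO_K}\ge\sum_\alpha\dim\calP_{\calO_\alpha}.
\end{equation}

\subsection{Dimension of the fibers}

Fix one of the rings $\calO$, with fraction field $F$ and valuation $v$. A subscript $\calO$ or $F$ denotes base change. Put $H=T(F)\cap\calG(\calO)$, and let $\Gamma$ be the subgroup $1+f^M\calL_\calO$ of $\calG(\calO)$. We identify perfect algebraic groups with their points over the residue field of $\calO$. Recall that an $\calO$-module of finite length then has dimension equal to its length.

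\begin{lemma}\label{L:points}
For $M$ sufficiently large, $\calP_\calO$ is the image of $H\Gamma$ in $\calG(\calO/f^N)$.
\end{lemma}

\begin{proof}
For $y\in\calL_\calO$, we have $\partial(1+f^My)\equiv1+f^M\psi(y)\pmod{f^N}$ and $s\psi(y)\in C_\calO$. So the image of $H\Gamma$ lies in $\calP_\calO$.

The map $\partial_F$ is smooth onto a closed subtorus of $\calG'_F$, so it has an analytic section near $1$. Hence there is a constant $c'$ such that, for all large $\nu$ and all $u\in\calG(\calO)$,
\begin{equation}\label{E:IFT}
\partial u\equiv1\pmod{f^\nu}\quad\Longrightarrow\quad u\in H\cdot(1+f^{\nu-c'}\gothg_\calO).
\end{equation}
Take $M$ so large that $2M-3c'\ge N$.

Let $u\in\calG(\calO)$ lift a point of $\calP_\calO$. Then $\partial u=1+f^My$ with $s(y)\in C_\calO$. By \eqref{E:IFT}, after dividing by an element of $H$, we may assume that $u=1+x$ with $x\in f^{M-c'}\gothg_\calO$. Then $\psi(x)\equiv f^My\pmod{f^N}$. Applying $s$ gives $\varepsilon x\in f^MC_\calO$.

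The element $x_0=x-\varepsilon x$ lies in $f^{M-c'}\gothg_\calO$ and is killed by $\psi$. So $\partial(1+x_0)\equiv1\pmod{f^{2M-2c'}}$. By \eqref{E:IFT} again, $1+x_0$ is congruent modulo $f^N$ to an element of $H$. Since $u\equiv(1+x_0)(1+\varepsilon x)\pmod{f^N}$, the lemma follows.
\end{proof}

Let $\widetilde\calG$ and $\widetilde\gothg$ be defined like $\calG_\calO$ and $\gothg_\calO$, using the normalization of $\calB_\calO$. Let $\calN$ be the finite type N\'eron model of $T_F$. It is smooth and affine, it maps to $\widetilde\calG$, and $\calN(\calO)=T(F)\cap\widetilde\calG(\calO)$. Put $\gothn=\Lie\calN$.

We use the following theorem of Chai, Yu and de Shalit \cite[\S\S11--12]{CY}. If $L/F$ is a finite Galois extension splitting $T_F$, and $v$ is extended to $L$, then
\begin{equation}\label{E:CY}
v\big(\det(\gothn\otimes_\calO\calO_L\to\calO_L\otimes\Lambda)\big)=\tfrac12\Art(\rho|_F).
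\end{equation}

Let $\delta\in\calB$ be the determinant of $E\otimes_R\calB\to\calB\otimes\Lambda$. The group $G$ acts on $\delta$ by signs, so $\delta^2\in R$. Let $\gamma\in R$ be the determinant of the inclusion $f^c\gothg\to\calL$. Put
\[
\Theta=\gamma^2f^{2Md}\delta^2\in R.
\]
This element is a unit in $R[1/f]$, and it does not depend on $\calO$.

\begin{proposition}\label{P:dim}
For $M$ sufficiently large, $2\dim\calP_\calO\le v(\Theta)-\Art(\rho|_F)$. Equality holds if $\calB_\calO$ is normal.
\end{proposition}

\begin{proof}
By the choice of $c$, the group $\Gamma$ contains $1+f^N\widetilde\gothg$. So $Q=\widetilde\calG(\calO)/\Gamma$ is a perfect algebraic group. Consider the homomorphisms
\[
\calP_\calO\longrightarrow Q\longleftarrow\calN(\calO/f^N).
\]
By Lemma~\ref{L:points}, the image of the first is the image of $H$. It is contained in the image of the second, with equality if $\calB_\calO$ is normal. The kernel of the first is $f^M\calL_\calO/f^N\gothg_\calO$, which has dimension $v(\gamma)$.

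We compute the kernel of the second. Since $T_F\to\widetilde\calG_F$ is a closed immersion, there is a constant $c''$, independent of $M$, such that every point of $\calN(\calO)\cap\Gamma$ is congruent to $1$ modulo $f^{M-c''}$ in $\calN$. Enlarge $c''$ so that $f^{c''}E_\calO\subseteq\gothn$, and take $2(M-c'')\ge N$.

The points of $\calN(\calO/f^N)$ that are congruent to $1$ modulo $f^{M-c''}$ form the group $f^{M-c''}\gothn/f^N\gothn$. On this group, the map to $Q$ is the linear map to $\widetilde\gothg/f^M\calL_\calO$. Since $\calL_\calO\cap\Lie T_F=E_\calO$, the kernel is $f^ME_\calO/f^N\gothn$.

Therefore the second image has dimension $\length(\gothn/f^ME_\calO)$. By \eqref{E:CY}, this length is $Md\,v(f)+v(\delta)-\frac12\Art(\rho|_F)$. Adding $v(\gamma)$ gives the result.
\end{proof}

\subsection{The inequality for Artin conductors}\label{S:ineq}

\begin{theorem}\label{T:artin}
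The inequality $(*)$ holds for every $R$ and every local homomorphism $R\to\calO_K$ that does not kill $f$.
\end{theorem}

\begin{proof}
\textbf{\underline{Step 1:}} The case of Hypothesis~\ref{H:dim2}.

The element $\Theta$ is a unit times a monomial in the $f_j$. So Lemma~\ref{L:generic} gives $v_K(\Theta)=\sum_\alpha v_\alpha(\Theta)$. Choose $M$ large enough for the finitely many rings $\calO$. Then \eqref{E:semicont} and Proposition~\ref{P:dim} give
\[
\Art(\rho|_K)\le\sum_\alpha\Art(\rho|_{\Frac\calO_\alpha}).
\]
Now $(*)$ follows from Lemma~\ref{L:generic} and Proposition~\ref{P:AS}(3).

\medskip
\textbf{\underline{Step 2:}} The case where $\dim R=2$ and $\calO_K$ is the completion of $R/(t)$, for a regular parameter $t$.

We use Cohen factorizations \cite[Theorem 1.1]{AFH}. Any local homomorphism $R\to\calO_K$ factors as $R\to R'\to\calO_K$, where $R'$ is complete local and flat over $R$, the ring $R'/\gothm_RR'$ is regular, and the second map is onto. The ring $R'$ is then regular. By Proposition~\ref{P:AS}(3), replacing $R$ by $R'$ does not increase the right side of $(*)$.

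First enlarge $K$ as in Proposition~\ref{P:AS}(4), and then take such a factorization. Since $\gothm_R$ generates $\gothm_K$, the ideal $\gothm_{R'}$ is generated by $\gothm_R$ and the kernel of $R'\to\calO_K$. If $R'/\gothm_RR'$ is not a field, some element of this kernel is a regular parameter of it. Dividing $R'$ by that element gives another factorization. So we may assume that $R'/\gothm_RR'$ is a field. Then $\dim R'=2$ and $R'/(t)=\calO_K$, and Step 1 applies.

\medskip
\textbf{\underline{Step 3:}} The general case.

By a Cohen factorization, we may assume that $\calO_K=R/(t_1,\dots,t_l)$, where the $t_i$ are part of a regular system of parameters. We use induction on $l$. The case $l=0$ is trivial.

For $l>0$, let $\mathfrak q$ be a prime of $R$ minimal over $(t_1,f)$. Step 2, applied to $R_{\mathfrak q}$, bounds the Artin conductor of $\rho$ at the divisor $\mathfrak q$ of $R/(t_1)$. These bounds say that replacing $R$ by $R/(t_1)$ does not increase the right side of $(*)$. This completes the induction.
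\end{proof}

\section{Hasse-Arf Theorems}

\subsection{Refined Hasse-Arf theorem}

\begin{theorem}\label{T:refined}
Let $K$ have residue characteristic $p$, and let $\rho$ be a representation of $G_K$ with finite monodromy. Then $\Rsw(\rho)\in\gr K\otimes_k\Sym\Omega_K$. In particular $\Swan(\rho)\in\ZZ$.
\end{theorem}

\begin{proof}
Use Notation~\ref{N:Omega}, and put $J^+=J\cup\{0\}$. Write $\Rsw(\rho)=\sum_mc_m\omega^m$, a finite sum over multi-indices $m$, with $c_m\in\gr_{-\Swan(\rho)}\bar K$ not all zero. We must show that every $c_m$ lies in $\gr K$.

\medskip
\textbf{\underline{Step 1:}} Rationality up to a power of $p$.

The group $G_K$ permutes the characters in the definition of $\Rsw(\rho)$, so it fixes each $c_m$. For a suitable $i$, we can write $c_m^{p^i}=c\,(\pi^{1/N})^a$ with $c\in\bar k$, $a\in\ZZ$ and $p\nmid N$. If $c\neq0$, invariance under inertia gives $N\mid a$. Invariance under $G_K$ then shows that $c$ is purely inseparable over $k$. Hence there is a smallest power $q\ge1$ of $p$ such that $c_m^q\in\gr K$ for all $m$.

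\medskip
\textbf{\underline{Step 2:}} Evaluation at a generic point.

We use the field constructed in \cite[\S3]{KS}. Let $L/K$ be a finite Galois extension over which $\rho$ is unramified. First pass to $K^{(p)}$, and put $\beta_0=u$. Then $\dlog\pi=\dlog\beta_0$, and $(\beta_j)_{j\in J^+}$ lifts a $p$-basis of the residue field.

Next take the Gauss extension in variables $z$ and $w_j$ $(j\in J^+)$. Adjoin compatible $p$-power roots of all $w_j$ and all $\beta_j-w_jz$, and complete. We are extracting roots of part of a $p$-basis, so the result is discretely valued, and its residue field has the $p$-basis $\{z\}$.

Finally, apply Proposition~\ref{P:cited}(1), and pass to the completed maximal unramified extension. Call the resulting field $K'$. Its residue field $k'$ is separably closed and still has the $p$-basis $\{z\}$. In $\Omega_{K'}$ we have
\[
\omega_j=\xi_j\,dz,\qquad\xi_j=w_j/\beta_j\in k'\qquad(j\in J^+).
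\]
The $\xi_j$ are algebraically independent over $k$, and hence over $\gr\bar K$. By Lemma~\ref{L:inj}, $\Rsw(\rho|_{K'})$ is a power of $dz$ times
\[
P=\sum_mc_m\xi^m.
\]

The representation $\rho|_{K'}$ factors through $\mathrm{Gal}(LK'/K')$. This extension has ramification index $1$. Its residue extension is purely inseparable, and it is monogenic because $[k':k'^p]=p$. Also, $p$ is not a uniformizer of $K'$. So $P\in\gr K'$ by Proposition~\ref{P:cited}(2).

\medskip
\textbf{\underline{Step 3:}} Descent.

Suppose that $q>1$. Write $d(c_m^q)=\sum_jc_{m,j}\,\omega_j$ with $c_{m,j}\in\gr K$. Since $P^q$ is a $p$-th power in $\gr K'$, we have
\[
0=d(P^q)=\sum_{m,j}c_{m,j}\,\xi^{qm}\xi_j\,dz.
\]
The monomials $\xi^{qm}\xi_j$ are pairwise distinct, because the exponent modulo $p$ determines $j$. So all $c_{m,j}$ vanish, and each $c_m^q$ is a $p$-th power in $\gr K$. As $\gr\bar K$ is a domain of characteristic $p$, it follows that $c_m^{q/p}\in\gr K$. This contradicts the minimality of $q$.
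\end{proof}

\subsection{Partial sums of breaks}

In this subsection we assume Hypothesis~\ref{H:snc}. We fix a homomorphism $R\to\calO_K$ such that all $r_j=v_K(t_j)$ are finite. To bound the breaks of $\rho|_K$, we may assume that $K$ has residue characteristic $p$. After localizing $R$ and discarding the $t_j$ that become units, we may also assume that the homomorphism is local.

\begin{construction}\label{C:roots}
Let $N\ge1$, and let $A$ be $N$ times the identity matrix. Extend the homomorphism to $R_A\to\calO_{K^{(N)}}$ by
\[
x_j\mapsto\varpi^{r_j},\qquad u_j\mapsto t_j/\varpi^{Nr_j}.
\]
Let $R^{(N)}$ be the localization of $R_A$ at the preimage of the maximal ideal. By Lemma~\ref{L:toric}, the data $(R^{(N)},x_j,K^{(N)})$ satisfy the same hypotheses as $(R,t_j,K)$, with the same $r_j$. All breaks, both over $K$ and along the divisors, are multiplied by $N$.
\end{construction}

\begin{lemma}\label{L:swan}
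We have $\Swan(\rho|_K)\le\sum_jr_jB_d(e_j)$.
\end{lemma}

\begin{proof}
Let $N$ be a multiple of $|G|$. If $p\notin(t_j)$, then $\rho$ is tame along $t_j$. By Abhyankar's lemma, it is then unramified along $x_j$. By Zariski-Nagata purity, $\rho$ extends to the complement in $\Spec R^{(N)}$ of those divisors $x_j=0$ that have characteristic $p$. Theorem~\ref{T:artin} and Proposition~\ref{P:AS}(2) give
\[
N\,\Swan(\rho|_K)\le\Art(\rho|_{K^{(N)}})\le\sum_jr_j\big(NB_d(e_j)+d\big).
\]
Divide by $N$ and let $N\to\infty$.
\end{proof}

We next construct the representations by which we shall twist.

\begin{lemma}\label{L:iterate}
Let $F$ be a complete discrete valuation field of residue characteristic $p$. Let $\mu,w\in\calO_F$. Assume that $\lambda=v_F(\mu)$ satisfies $0<2\lambda\le v_F(p)$, with $\mu\ne0$, and that the residue of $w$ is not a $p$-th power. Let $q>1$ be a power of $p$, and let $P_h$ be the $h$-th iterate of $P(X)=X^q+\mu X$.

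Then the permutation representation on the roots of $P_h(X)-w$ has the break $0$ with multiplicity $1$. Its other breaks are $(\nu+\frac1{q-1})\lambda$, with multiplicity $q^\nu-q^{\nu-1}$, for $1\le\nu\le h$.
\end{lemma}

\begin{proof}
The reduction $X^{q^h}-\bar w$ is irreducible. So $\calO_F[X]/(P_h-w)$ is a discrete valuation ring of ramification index $1$ over $\calO_F$. By Proposition~\ref{P:AS}(1) and (2), the number of breaks less than $a$ equals the number of geometric components of $\{v_F(P_h(X)-w)\ge a\}$.

For integral $y$, consider the polynomial $P(y+Z)-P(y)$ in $Z$. It is monic of degree $q$, its linear coefficient has valuation $\lambda$, and its other coefficients are divisible by $p$. So its nonzero roots all have valuation $\lambda/(q-1)$.

Say that a disc $\{v_F(X-y)\ge a\}$ has depth $a$. If $a>q\lambda/(q-1)$, the preimage under $P$ of a disc of depth $a$ consists of $q$ disjoint discs of depth $a-\lambda$. Otherwise it is one disc of depth $a/q$. Iterating, we find $q^\nu$ components, where $\nu$ is the number of $i\in\{1,\dots,h\}$ with $a>(i+\frac1{q-1})\lambda$.
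\end{proof}

\begin{proposition}\label{P:partial}
For every $i$, we have $B_i(\rho|_K)\le\sum_jr_jB_i(e_j)$.
\end{proposition}

\begin{proof}
Put $s_j=b_i(e_j)$ and $s=\sum r_js_j$. If all $s_j$ vanish, Lemma~\ref{L:swan} suffices.

Otherwise, choose an integer $h\ge2\max s_j$, and then an integer $N\geq 1$ such that all $Ns_j/h$ are integers. If $s_j>0$, then $t_j$ divides $p$, so $x_j^N$ divides $p$ in $R^{(N)}$. After applying Construction~\ref{C:roots}, we may therefore assume that all $s_j/h$ are integers, and that $\mu=\prod t_j^{s_j/h}$ satisfies $\mu^2\mid p$.

Replace $R$ by the localization of $R[w]$ at $\gothm_RR[w]$, and replace $K$ by its Gauss extension in $w$. This changes no breaks. Consider the finite free $R$-algebra $R[X]/(P_h-w)$. In it, the derivative of $P_h$ is $\mu^h$ times a unit. So it is \'etale over $R[1/\mu]$, and it defines a permutation representation $\sigma_q$ of dimension $q^h$.

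Let $F$ be $K$ or one of the $K_{e_j}$, and put $\lambda=v_F(\mu)$. Thus $h\lambda=s$ for $F=K$, and $h\lambda=s_j$ for $F=K_{e_j}$. We claim that
\[
\lim_{q\to\infty}q^{-h}\,\Swan\big((\rho\otimes\sigma_q)|_F\big)=\sum_{l=1}^d\max\big(b_l(\rho|_F),\,h\lambda\big).
\]
If $\lambda=0$, then $\sigma_q|_F$ is unramified and the claim is clear. If $\lambda>0$, Lemma~\ref{L:iterate} shows that a proportion $1-1/q$ of the breaks of $\sigma_q$ equal $(h+\frac1{q-1})\lambda$, and that the others are smaller. For large $q$, this number is not a break of $\rho|_F$. A tensor product of pieces with distinct breaks has the larger one as its only break. The claim follows.

Apply Lemma~\ref{L:swan} to $\rho\otimes\sigma_q$ and pass to the limit. We obtain
\[
\sum_l\max\big(b_l(\rho|_K),s\big)\le\sum_jr_j\sum_l\max\big(b_l(e_j),s_j\big).
\]
The left side is at least $B_i(\rho|_K)+(d-i)s$. The right side equals $\sum_jr_jB_i(e_j)+(d-i)s$.
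\end{proof}

\begin{theorem}\label{T:traits}
Assume Hypothesis~\ref{H:snc}.
\begin{enumerate}
\item[(1)] For every homomorphism $R\to\calO_K$ with all $r_j=v_K(t_j)$ finite, we have $B_i(\rho|_K)\le B_i(r)$.
\item[(2)] For all $r,r'\in\QQ_{\ge0}^n$, we have $B_i(r+r')\le B_i(r)+B_i(r')$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Extend the homomorphism to $R_r$ by $x\mapsto\pi$ and $u_j\mapsto t_j/\pi^{r_j}$. Localize $R_r$ at the preimage of $\gothm_K$. Now apply Proposition~\ref{P:partial} to the single divisor $x=0$, and use Lemma~\ref{L:toric}.

(2) We may assume that $r,r'\in\NN^n$. Let $A$ have the columns $r$ and $r'$. Apply Proposition~\ref{P:partial} to $R_A^\circ$ and its monomial valuation $v_{(1,1)}$, and use Lemma~\ref{L:toric} again.
\end{proof}

\subsection{Continuity at the boundary}

A convex function can jump at the boundary of its domain. In this subsection we show that $B_i$ does not. This is the only place where we use excellence.

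\begin{proposition}\label{P:cont}
Assume Hypothesis~\ref{H:snc}, with $R$ excellent. For $r,r'\in\NN^n$, we have $\lim_{M\to\infty}B_i(r+r'/M)=B_i(r)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{T:traits}(2), it is enough to show that $\liminf b_i(r+r'/M)\ge b_i(r)$ for each $i$. By Lemma~\ref{L:toric}, we may assume that $R$ has dimension $2$ and parameters $x,y$, and that $r=(1,0)$ and $r'=(0,1)$. We may assume that $p\in(x)$, since otherwise $b_i(r)=0$.

Let $k$ be the residue field of $R$, and put $\calK=\Frac R$. Let $L/\calK$ be the Galois extension cut out by $\rho$, and write $G$ for its group. Put $v_\infty=v_{(1,0)}$ and $v_M=v_{(1,1/M)}$. We index ramification groups on the scale of these valuations.

\medskip
\textbf{\underline{Step 1:}} One integral model for all the valuations.

Let $\hat v$ be the composite of the $x$-adic valuation with the $y$-adic valuation of $R/(x)$. Let $\hat\calO$ be its valuation ring. Let $S_c$ be the localization of $R[x/y^c]$ at $(x/y^c,y)$. For $c$ large, any given $g\in\calK^\times$ is a unit of $S_c$ times $x^ay^b$, where $(a,b)=\hat v(g)$. It follows that $\hat\calO=\bigcup_cS_c$, and that $v_M(g)\to v_\infty(g)$.

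We may assume that every extension of $\hat v$ to $L$ has ramification index $1$. To arrange this, use Lemma~\ref{L:toric} with $A$ equal to $|G|$ times the identity. This replaces $\calK$ by $\calK(x',y')$, where $x=u_1x'^{|G|}$ and $y=u_2y'^{|G|}$. The initial forms of $x'$ and $y'$ are algebraically independent over the graded field of $\calK$, and hence over that of $L$. So the value group of $L(x',y')$ is generated by that of $L$ and the values of $x'$ and $y'$. The values of $x'$ and $y'$ generate $|G|^{-1}$ times the value group of $\calK$, which contains that of $L$.

Let $H\subseteq G$ be a subgroup. The extension $L^H/\calK$ has no defect at $\hat v$, because it is separable and $R/(x)$ is excellent. So the residue degrees of the places above $\hat v$ add up to $[L^H:\calK]$. Lift a $k$-basis of the product of their residue fields. The lifts form an $\hat\calO$-basis of the integral closure of $\hat\calO$ in $L^H$. Their structure constants lie in some $S_c$. We obtain a finite free $S_c$-algebra $\calB\subset L^H$ whose closed fiber is a product of fields.

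For $M>c$, the valuation ring of $v_M$ dominates $S_c$. It has the uniformizer $y$ and the residue field $k(x/y^M)$, which is purely transcendental over $k$. So the base change of $\calB$ to this ring has reduced closed fiber. It is therefore the maximal order, and all ramification indices are $1$. The same conclusion holds at $v_\infty$, by localization from $\hat\calO$. Taking $H=1$, we see from Proposition~\ref{P:AS}(2) that the two filtrations on $G$ agree at $v_\infty$ and at $v_M$ for $M$ large.

\medskip
\textbf{\underline{Step 2:}} Ramification groups in terms of Taylor coefficients.

Write $\calB=S_c[X_1,\dots,X_l]/I$. The ring $\calB$ is regular and semilocal, so $I/I^2$ is free of rank $l$. Choose $\Phi=(\Phi_1,\dots,\Phi_l)$ in $I$ lifting a basis. Let $z\in L^l$ be the point given by the inclusion $\calB\subset L$. The map $\Phi$ is \'etale at $z$, so it has a formal inverse
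\[
\Psi(Y)=z+\sum_{\alpha\ne0}c_\alpha Y^\alpha,\qquad c_\alpha\in L^l.
\]
Let $v$ be an extension to $L$ of $v_\infty$, or of $v_M$ with $M>c$. Let $\Fil^a_v\subseteq G$ be its non-logarithmic ramification groups. For rational numbers $0<a<a'$, we claim that
\begin{equation}\label{E:taylor}
\Fil^a_v\subseteq H\quad\Longrightarrow\quad v(c_\alpha)\ge-a|\alpha|\text{ for all }\alpha\quad\Longrightarrow\quad\Fil^{a'}_v\subseteq H.
\end{equation}

Since $I=(\Phi)+I^2$, the space $AS^a$ of $\calB$ is the part of $\{v(\Phi)\ge a\}$ in the unit polydisc that specializes into $\Spec\calB$. The $I$-adic completion of the polynomial ring over the completed valuation ring is finite and flat over the power series ring in $\Phi$. So $\Phi$ makes $AS^a$ finite and flat over the polydisc $\{v(Y)\ge a\}$. Its fiber over $0$ is reduced, with points $\Hom_\calK(L^H,L)$.

Suppose that $\Fil^a_v\subseteq H$. By Proposition~\ref{P:AS}(1), the component of $z$ contains no other point of this fiber. So it maps isomorphically onto the polydisc. The inverse map is $\Psi$, and its coordinates are bounded by $1$. This proves the first implication.

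Now suppose that the inequalities hold. Then $\Psi$ converges on $\{v(Y)\ge a'\}$, with values in the residue class of $z$. So it is a section of the finite map from $AS^{a'}$ to this polydisc. Both spaces are smooth of dimension $l$, so the image of the section is a connected component. It meets the fiber over $0$ only in $z$. Hence $\Fil^{a'}_v$ fixes $z$, which proves the second implication.

\medskip
\textbf{\underline{Step 3:}} Passage to the limit.

Suppose that $b_i(1,1/M)<a<a'<b_i(1,0)$ for infinitely many $M$, with $a$ and $a'$ rational. Extend each $v_M$ to $L$. For infinitely many of these $M$, the group $\Fil^a_{v_M}$ is one fixed subgroup $H$. It satisfies $\dim\rho^H\ge d-i+1$.

For each $g\in L^\times$, the numbers $v_M(g)$ are bounded, as one sees from the minimal polynomial of $g$. Take their limit along a nonprincipal ultrafilter on this set of $M$. We get a valuation $v$ of $L$ extending $v_\infty$. By \eqref{E:taylor}, we have $v_M(c_\alpha)\ge-a|\alpha|$, and hence $v(c_\alpha)\ge-a|\alpha|$. By \eqref{E:taylor} again, $\Fil^{a'}_v\subseteq H$. So at least $d-i+1$ of the breaks at $v_\infty$ are less than $a'$. This contradicts $b_i(1,0)>a'$.
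\end{proof}

\subsection{Hasse-Arf theorem over regular local rings}

The next lemma is a variant of \cite[Theorem 2.4.2]{Ked1}. We include a proof because our functions are defined only at rational points.

\begin{lemma}\label{L:poly}
Let $g:\QQ^n_{\ge0}\to\QQ_{\ge0}$ be homogeneous and subadditive. Suppose that $g(\NN^n)\subseteq\ZZ$, and that $g(r+r'/M)\to g(r)$ for all $r,r'\in\NN^n$. Then $g$ is the maximum of finitely many linear forms with integer coefficients.
\end{lemma}

\begin{proof}
The function $g$ is convex, and $0\le g(r)\le\sum r_jg(e_j)$. So it is locally Lipschitz on $\QQ^n_{>0}$, and it extends to a convex homogeneous function on $\RR^n_{>0}$. Let $\Sigma$ be the set of $a\in\ZZ^n$ such that $\langle a,\cdot\rangle\le g$ on $\RR^n_{>0}$. Every $a\in\Sigma$ satisfies $a_j\le g(e_j)$. By Dickson's lemma, there is a finite set $\Xi\subseteq\Sigma$ such that every element of $\Sigma$ lies below an element of $\Xi$.

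Let $\xi\in\RR^n_{>0}$ be a point where $g$ is differentiable. Choose $r_\nu\in\NN^n$ with $r_\nu/\nu\to\xi$. The integer $g(r_\nu+e_j)-g(r_\nu)$ lies between the $j$-th coordinates of subgradients of $g$ at $r_\nu/\nu$ and at $(r_\nu+e_j)/\nu$. These subgradients tend to $\nabla g(\xi)$. Hence $\nabla g(\xi)\in\ZZ^n$.

By convexity and homogeneity, $\nabla g(\xi)\in\Sigma$ and $g(\xi)=\langle\nabla g(\xi),\xi\rangle$. So $g(\xi)=\max_{a\in\Xi}\langle a,\xi\rangle$. Such points $\xi$ are dense, so this identity holds on all of $\RR^n_{>0}$. The limit hypothesis, with $r'=(1,\dots,1)$, extends it to the boundary.
\end{proof}

\begin{theorem}\label{T:polyhedral}
Assume Hypothesis~\ref{H:snc}, with $R$ excellent. Then $B_d$, and each $d!\,B_i$, is the maximum on $\QQ^n_{\ge0}$ of finitely many linear forms with integer coefficients.
\end{theorem}

\begin{proof}
Let $r\in\NN^n$. Theorem~\ref{T:refined} gives $B_d(r)\in\ZZ$. An irreducible constituent of $\rho|_{K_r}$ has a single break and has dimension at most $d$. So the same theorem gives $d!\,b_i(r)\in\ZZ$. The remaining hypotheses of Lemma~\ref{L:poly} are Theorem~\ref{T:traits}(2) and Proposition~\ref{P:cont}.
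\end{proof}

\begin{remark}\label{R:l-adic}
Let $\rho$ be a representation of a finite group over a finite field of characteristic $\ell\ne p$. Its Brauer character is the restriction of a virtual character in characteristic zero. Breaks and refined Swan conductors depend only on the restriction to a $p$-subgroup.

Hence $\Rsw(\rho)$ is a polynomial over $\gr\bar K$ which is a quotient of two polynomials over $\gr K$. It is therefore a polynomial over $\gr K$. Likewise, $B_d$ is the difference of two functions as in Theorem~\ref{T:polyhedral}, so it is continuous and piecewise linear with integer coefficients. By reduction modulo $\ell$, both conclusions hold for lisse $\ell$-adic sheaves with arbitrary monodromy. This argument does not give convexity.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields, \emph{Amer. J. Math.} 124 (2002), 879--920.

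\bibitem{Andre} Y. Andr\'e, Structure des connexions m\'eromorphes formelles de plusieurs variables et semi-continuit\'e de l'irr\'egularit\'e, \emph{Invent. Math.} 170 (2007).

\bibitem{AFH} L. Avramov, H.-B. Foxby and B. Herzog, Structure of local homomorphisms, \emph{J. Algebra} 164 (1994), 124--145.

\bibitem{Bah} A. Bah, Variation of the Swan conductor of an $\mathbb F_\ell$-sheaf on a rigid annulus, arXiv preprint, 2022.

\bibitem{Borger} J. Borger, Conductors and the moduli of residual perfection, \emph{Math. Ann.} 329 (2004), 1--30.

\bibitem{CY} C.-L. Chai and J.-K. Yu, Congruences of N\'eron models for tori and the Artin conductor (with an appendix by E. de Shalit), \emph{Ann. of Math.} 154 (2001), 347--382.

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie, \emph{Publ. Math. IH\'ES} 28 (1966).

\bibitem{Hu} H. Hu, Ramification and nearby cycles for $\ell$-adic sheaves on relative curves, \emph{Tohoku Math. J.} 67 (2015), 153--194; arXiv:1307.1638.

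\bibitem{HuLog} H. Hu, Logarithmic ramifications of \'etale sheaves by restricting to curves, arXiv:1704.04734.

\bibitem{HT} H. Hu and J.-B. Teyssier, Semi-continuity for conductor divisors of \'etale sheaves, arXiv:2502.11063.

\bibitem{HY} H. Hu and E. Yang, Semi-continuity for total dimension divisors of \'etale sheaves, arXiv:1511.04866.

\bibitem{Kato} K. Kato, Swan conductors with differential values, \emph{Adv. Stud. Pure Math.} 12 (1987), 315--342.

\bibitem{KS} K. Kato and T. Saito, Coincidence of two Swan conductors of abelian characters, \emph{\'Epijournal G\'eom. Alg\'ebrique} 3 (2019), Article 15.

\bibitem{Ked1} K. S. Kedlaya, Semistable reduction for overconvergent $F$-isocrystals, III: local semistable reduction at monomial valuations, \emph{Compos. Math.} 145 (2009), 143--172.

\bibitem{Ked2} K. S. Kedlaya, Swan conductors for $p$-adic differential modules, II: global variation, \emph{J. Inst. Math. Jussieu} 10 (2011), 191--224.

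\bibitem{Laumon} G. Laumon, Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne), \emph{Ast\'erisque} 82--83 (1981), 173--219.

\bibitem{Ramero} L. Ramero, Local monodromy in non-archimedean analytic geometry, \emph{Publ. Math. IH\'ES} 102 (2005), 167--280.

\bibitem{Saito3} T. Saito, Ramification of local fields with imperfect residue fields III, \emph{Math. Ann.} 352 (2012), 567--580.

\bibitem{SaitoGr} T. Saito, Graded quotients of ramification groups of local fields with imperfect residue fields, \emph{Amer. J. Math.} 145 (2023); arXiv:2004.03768.

\bibitem{Xiao} L. Xiao, On ramification filtrations and $p$-adic differential equations, II: mixed characteristic case, \emph{Compos. Math.} 148 (2012), 415--463; arXiv:0811.3792.

\end{thebibliography}

\end{document}
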